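\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mt}{\mathbb{T}}
\newcommand{\mh}{\mathbb{H}}
\newcommand{\my}{\mathbb{Y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\diverg}{\operatorname{div}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\numberwithin{equation}{section}

\title{Regularization by Lipschitz transport noise\\ for 2D Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

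\begin{document}
\maketitle

\begin{abstract}
An arbitrarily small transport noise with Lipschitz coefficients is shown to regularize the 2D Euler equations. For every bounded initial vorticity, the stochastic flow and its inverse are almost surely H\"older continuous with every exponent less than one, at all times. This is false without noise. Strong existence and pathwise uniqueness are also proved for unbounded vorticities whose $L^p$ norms grow like $(\log p)^{6/5}$, which is beyond Yudovich's Osgood condition. Both results follow from a bound on the strain along trajectories.
\end{abstract}

\section{Introduction}

We study the 2D Euler equation with transport noise,
\begin{equation}\label{euler}
d\xi+u\cdot\nabla\xi\,dt+\sum_q\sigma_q\cdot\nabla\xi\circ dW^q=0,\qquad u=K*\xi,
\end{equation}
on the torus $\mt^2=(\mr/2\pi\mathbb Z)^2$. Here $K$ is the Biot--Savart kernel, the $W^q$ are independent Brownian motions and the $\sigma_q$ are divergence-free vector fields. Our purpose is to show that a noise with \emph{Lipschitz} coefficients, in the sense that
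\begin{equation}\label{lip}
\sup_x\sum_q\big(|\sigma_q(x)|^2+|D\sigma_q(x)|^2\big)<\infty,
\end{equation}
can make \eqref{euler} better behaved than the deterministic equation.

The deterministic theory of Yudovich \cite{Y1} has two well known limitations. First, the flow of a bounded vorticity is H\"older continuous only with an exponent $e^{-Ct}$. Bahouri and Chemin \cite{BC} showed that this decay really occurs, and it causes a progressive loss of regularity of the vorticity \cite{J,DMS}. Second, uniqueness extends to unbounded vorticities with $\|\xi\|_{L^p}\le\Theta(p)$ under the Osgood condition
\begin{equation}\label{osgood}
\int^\infty\frac{dp}{p\,\Theta(p)}=\infty,
\end{equation}
see \cite{Y2,CS}. This allows $\Theta(p)=\log p$, but no higher power of $\log p$. Non-uniqueness for unforced $L^p$ vorticity has recently been obtained in \cite{Ch,Co,HQSZ}. See also \cite{conv}, where weak solutions branch off from flows with $\Theta(p)=(\log p)^\alpha$, $\alpha>1$.

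Brze\'zniak, Flandoli and Maurelli \cite{BFM} proved that Yudovich's theorem for bounded vorticity survives under \eqref{lip}, with a flow which is H\"older continuous for some positive exponent. Pathwise versions are in \cite{RT,GLN}. In these works the noise is a perturbation to be controlled. Smooth noise is known to prevent the collapse of finitely many point vortices \cite{FGP}. For the PDE, however, the improvements of the uniqueness theory that we know of all use a rough noise of Kraichnan type \cite{GL,CM,BG,GLP}, which acts on negative Sobolev norms like a fractional Laplacian. For a noise of H\"older exponent $\alpha$, the result of \cite{BG} covers $L^p$ vorticity with $p\ge1/(1-\alpha)$. This range shrinks to bounded vorticity as $\alpha\to1$.

There is a simple reason to expect nothing more under \eqref{lip}. At scale $r$, a bounded vorticity can deform the fluid at rate $\log(1/r)$, while the noise deforms it at a bounded rate. So the noise is negligible in size exactly where the difficulty lies.

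We prove that an explicit noise satisfying \eqref{lip}, of arbitrarily small intensity, nevertheless overcomes both limitations. The flow belongs to $C^\alpha$ for every $\alpha<1$ at all times, and the equation is well posed for $\Theta(p)=(\log p)^{6/5}$. The mechanism is not dissipation. To sustain a strain of order $\log(1/r)$, the vorticity must stay very precisely aligned with the contracting direction of the flow that it generates. The strain amplifies the noise, which then destroys this alignment. Thus the proof uses the relation $u=K*\xi$ in an essential way.

Several ingredients have antecedents. The description of the velocity near a point as a sum of linear strains generated by annuli goes back to Kiselev and \v Sver\'ak \cite{KS}. The resulting picture, in which large scales deform small ones linearly, is the one used for corners of patches in \cite{EJ,EJo}. Lemma \ref{average} is in the spirit of Makarov's theorem \cite{M} that Bloch functions grow slowly along typical rays. Section \ref{sec:vort} uses commutators as in \cite{DL}, a composition estimate in $BMO$ as in \cite{BK}, and Yudovich's Osgood argument. A gain of regularity along trajectories of a \emph{prescribed} random field is obtained in \cite{CHR} by a different mechanism.

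\section{The main results}

\begin{condition}\label{noise}
Fix $\kappa\in(0,1]$. For $j\ge2$ let
\[
k_j=\lceil\exp(j\log^3j)\rceil,\qquad \rho_j=1/k_j,\qquad \eps_j=\frac{\kappa}{\sqrt j\,\log j}.
\]
The noise coefficients are the fields
\[
\eps_j\rho_j\sin(k_jx_2)e_1,\quad \eps_j\rho_j\cos(k_jx_2)e_1,\quad
\eps_j\rho_j\sin(k_jx_1)e_2,\quad \eps_j\rho_j\cos(k_jx_1)e_2 .
\]
These four fields, with their Brownian motions, form the $j$-th \emph{shell}. We write $q\in[j]$ if $\sigma_q$ belongs to it.
\end{condition}

Condition \ref{noise} is assumed throughout. We have $\sum_q|D\sigma_q|^2=2\sum_j\eps_j^2\le C\kappa^2$ and $\sum_q\sigma_q\otimes\sigma_q=\nu I$, with $\nu=\sum_j\eps_j^2\rho_j^2$. So the hypotheses of \cite{BFM} hold, for the full noise and for any set of shells. Equation \eqref{euler} is understood in the It\^o form
\begin{equation}\label{weak}
d\lan\xi,\psi\ran=\lan\xi,u\cdot\nabla\psi+\tfrac\nu2\Delta\psi\ran\,dt+\sum_q\lan\xi,\sigma_q\cdot\nabla\psi\ran\,dW^q,\qquad\psi\in C^\infty(\mt^2).
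\end{equation}

We use the following results of \cite[Sections 2, 4 and 5]{BFM}. For $\xi_0\in L^\infty$ there is a unique bounded solution, and it is adapted to the Brownian filtration. The equation
\[
dX=u_t(X)\,dt+\sum_q\sigma_q(X)\,dW^q
\]
has pathwise unique solutions. From any initial time $t'$ they form a continuous measure-preserving flow $\Phi_{t',t}$, and $\xi_t=(\Phi_{t',t})_\#\xi_{t'}$. In particular the $L^p$ norms of $\xi$ do not increase. We put $\Phi_t=\Phi_{0,t}$. The same holds for initial data which are measurable at the initial time and bounded by a constant. Estimates which are uniform over deterministic data then apply conditionally.

Fix a smooth radial probability density $\varphi$ supported in the unit disc. Let $\varphi_r=r^{-2}\varphi(\cdot/r)$ and $f^r=\varphi_r*f$. Our basic estimate is the following.

\begin{theorem}\label{strain}
There is $s_0=s_0(\kappa)$ with the following property. Let $s\ge s_0$, $1\le a\le\log^2s$, $\|\xi_0\|_{L^\infty}\le a$ and $T\ge(\log s)^8/(as)$. Then, for $r=e^{-s}$ and every $x\in\mt^2$,
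\[
\PP\left(\frac1T\int_0^T\big|\nabla u^r_t(\Phi_t(x))\big|\,dt>\frac{as}{(\log s)^{1/5}}\right)\le e^{-s\log s}.
\]
\end{theorem}

The trivial bound on the integrand is $Cas$. Without noise this order is attained, at the origin and for all times, by the stationary Bahouri--Chemin vorticity $\operatorname{sgn}(\sin x_1\sin x_2)$.

The result on the flow is as follows.

\begin{theorem}\label{flow}
Let $\xi_0\in L^\infty(\mt^2)$ and $T>0$. There is a constant $C_T=C(T,\kappa,\|\xi_0\|_{L^\infty})$ such that, almost surely, the maps $\Phi_t$, $t\le T$, are homeomorphisms and
\[
\sup_{t\le T}\left|\log\frac{|\Phi_t(x)-\Phi_t(x')|}{|x-x'|}\right|\le\frac{C_T\,s}{(\log s)^{1/5}},\qquad s=\log\frac1{|x-x'|},
\]
for all $x\ne x'$ closer than a random positive distance. In particular, almost surely, $\Phi_t$ and $\Phi_t^{-1}$ belong to $C^\alpha$ for every $\alpha<1$ and every $t\ge0$.
\end{theorem}

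\begin{corollary}\label{noloss}
Let $\xi_0\in L^\infty\cap W^{\alpha,p}$, with $0<\alpha<1$ and $1\le p\le\infty$. Almost surely, $\xi_t\in W^{\alpha',p}$ for every $\alpha'<\alpha$ and every $t\ge0$.
\end{corollary}

We turn to unbounded vorticity. Let $\my$ be the space with norm
\[
\|\xi\|_\my=\sup_{p\ge3}\,(\log p)^{-6/5}\|\xi\|_{L^p}.
\]
It contains functions with singularities of size $(\log\log(1/|x|))^{6/5}$, for which \eqref{osgood} fails.

\begin{definition}
A $\my$-solution on $[0,T]$ is an adapted process $\xi$, with weakly continuous paths in $L^4$, which satisfies \eqref{weak} and for which $\sup_t\|\xi_t\|_\my$ is bounded by a deterministic constant.
\end{definition}

\begin{theorem}\label{vort}
Let $\xi_0\in\my$ and $T>0$. On any filtered probability space carrying the Brownian motions $W^q$, there is a unique $\my$-solution with datum $\xi_0$. It is adapted to the Brownian filtration. On bounded subsets of $\my$, the map $u_0\mapsto u$ is uniformly continuous from $L^2(\mt^2)$ to $C([0,T];L^2(\Omega\times\mt^2))$.
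\end{theorem}

\begin{remark}
Some non-degeneracy of the noise is necessary in Theorems \ref{strain} and \ref{flow}, since constant fields can be removed by a translation. We do not know whether the theorems hold for a $C^\infty$ noise, and the exponents $1/5$ and $6/5$ are not optimized. We do not prove that deterministic uniqueness fails among $\my$-solutions.
\end{remark}

\subsection{The strategy}

Follow one particle. The velocity gradient at scale $e^{-s}$ is a sum of contributions $M_j$ of annuli centred at the particle, one annulus for each gap between two shells. Let $L_j$ be the contribution of all the scales larger than the $j$-th annulus. The square of the total gradient is essentially $2\sum_jL_j:M_j$. So it is enough to improve on the trivial bound for the time integral of each $L_j:M_j$.

In the $j$-th annulus the fluid is deformed, to a first approximation, by the linear flow generated by $L_j$ and by the outer noise. We regard this flow as a path in the hyperbolic plane. Then $\int L_j:M_j\,dt$ is the integral of a one-form along the path. Measure the deformation by the ratio of its singular values. There are three regimes.

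While the deformation is well below $s$, the form is exact, so back-and-forth motions cancel. When the deformation is well above $s$, the tilt of order $1/s$ produced by the $j$-th shell has been amplified. The potential of the form is then evaluated in a random direction, where its increments are bounded on average. Near the threshold $s$ we have no information, but a geodesic crosses this region quickly.

Section \ref{sec:det} contains the geometric facts and Section \ref{sec:sto} the proof of Theorem \ref{strain}. The two applications are in Sections \ref{sec:flow} and \ref{sec:vort}.

\subsection{Properties of $K$ and other useful facts}

The constants $C,c>0$ depend only on $\kappa$ and $\varphi$. Matrices carry the Hilbert--Schmidt norm and scalar product, so $|H^{-1}|=|H|$ on $SL_2(\mr)$. Functions on $\mt^2$ are extended periodically. Flows are lifted to $\mr^2$, where they still preserve the Lebesgue measure.

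Near the origin, $K$ differs from $K_0(y)=y^\perp/(2\pi|y|^2)$ by a smooth function, and $K$ is harmonic away from the origin. Hence, for $r\le1/2$ and $0\le i\le2$,
\begin{equation}\label{kernel}
K^r=K\ \text{ for }|y|>r,\qquad |\nabla^iK^r(y)|\le C(r+|y|)^{-1-i},\qquad\|K-K^r\|_{L^1}\le Cr.
\end{equation}
The matrix $\mathsf m=\nabla K_0$ is symmetric, traceless, even and homogeneous of degree $-2$. If $|\xi|\le a$ and $u=K*\xi$, then \eqref{kernel} gives, for $r'<r$ and $y\in\mr^2$,
\begin{gather}
|u-u^r|\le Car,\qquad|\nabla u^r|\le Ca\log(1/r),\qquad|\nabla^2u^r|\le Ca/r,\label{u1}\\
\nabla u^{r'}(x)-\nabla u^r(x)=\int_{r'<|y|<r}\mathsf m(y)\,\xi(x+y)\,dy+O(a),\label{u2}\\
|u(x+y)-u(x)-\nabla u^r(x)y|\le Ca|y|\big(1+|\log(|y|/r)|\big).\label{u3}
\end{gather}
We often use the exponential inequality $\PP(\sup|M|>b)\le2e^{-b^2/2v}$, valid for a continuous local martingale with $M_0=0$ and bracket at most $v$.

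\section{The deterministic part}\label{sec:det}

Fix $1\le m\le n$ and an annulus $\mc A=\{r_1<|y|<r_2\}$ with $\log(r_2/r_1)\le Cn$. Put $\mu=\mathsf m\,1_{\mc A}$. For a function $f$ on $\mr^2$ with $|f|\le a$, and for $H\in SL_2(\mr)$, let
\[
\mc M_f(H)=\int f(y)\,\mu(Hy)\,dy .
\]
This is the strain generated at the origin by the part of the deformed vorticity $f\circ H^{-1}$ which lies in $\mc A$.

Let $\mh=SO_2\backslash SL_2(\mr)$ be the hyperbolic plane, with
\[
2\cosh d([H],[H'])=|HH'^{-1}|^2 .
\]
Right multiplications are isometries. For a traceless matrix $E$, write $EH$ for the tangent vector of the curve $[e^{tE}H]$ at $t=0$. Its length is comparable to the norm of the symmetric part of $E$. Since $\mu$ is symmetric and covariant under rotations, the formula
\[
\alpha_f(EH)=E:\mc M_f(H)
\]
defines a one-form on $\mh$, with $|\alpha_f|\le Can$. This form is almost exact.

\begin{lemma}\label{potential}
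The function
\[
h_f([H])=-\frac1{2\pi}\int_{\mc A}f(y)\,\frac{Hy\cdot H(y^\perp)}{|Hy|^2}\,\frac{dy}{|y|^2}
\]
satisfies $|\nabla h_f|+|\nabla^2h_f|\le Can$ on $\mh$. Moreover $|\alpha_f-dh_f|\le Cam$ wherever $|H|\le e^m$.
\end{lemma}

\begin{proof}
Let $v=Hy$, $w=H(y^\perp)$ and $b=v\cdot w/|v|^2$. Then $w=bv+|y|^2v^\perp/|v|^2$. Let $E_0$ be the symmetric part of $E$. The derivative of $b$ in the direction $EH$ is
\[
\frac{2\,v\cdot E_0(w-bv)}{|v|^2}=2|y|^2\,\frac{v\cdot E_0v^\perp}{|v|^4}=-2\pi|y|^2\,E:\mathsf m(v).
\]
Therefore $dh_f(EH)=E:\int_{\mc A}f(y)\mathsf m(Hy)\,dy$. This expression and its derivative are bounded by a multiple of $a\int_{\mc A}|Hy|^{-2}dy=2\pi a\log(r_2/r_1)$. Finally, $H\mc A$ and $\mc A$ differ only within two annuli of logarithmic width $2m$. This gives the last assertion.
\end{proof}

We need two elementary facts about $\mh$. For a path $\gamma$ and a time interval $I$, the hyperboloid model gives a point $z_*$ and a number $b\ge|I|$ such that
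\begin{equation}\label{bary}
\int_I\cosh d(z,\gamma_t)\,dt=b\cosh d(z,z_*)\qquad\text{for all }z .
\end{equation}
Along a geodesic parametrized by arclength $\theta$, the function $\cosh d(\cdot,z_*)$ is a multiple of $\cosh(\theta-\theta_0)$. Hence
\begin{equation}\label{cross}
\text{a geodesic meets }\{b_1\le\cosh d(\cdot,z_*)\le b_2\}\text{ in length at most }2\log(2b_2/b_1).
\end{equation}

The next lemma expresses the cancellation of back-and-forth motions.

\begin{lemma}\label{cancel}
Let $h\in C^2(\mh)$ satisfy $|\nabla h|\le1$. Let $\mc C_1\supset\dots\supset\mc C_k$ be closed balls of radius at most $\varrho$, and let $p_1,\dots,p_{k+1}\in\mh$. Then
\[
\Big|\sum_{i=1}^k\int_{[p_i,p_{i+1}]\cap\,\mc C_i}dh\Big|\le C(\varrho+k).
\]
\end{lemma}

\begin{proof}
Let $z_i$ and $\varrho_i$ be the centre and the radius of $\mc C_i$, and put $\chi_i=\min\{1,(\varrho_i-d(\cdot,z_i))_+\}$. By \eqref{cross}, replacing $1_{\mc C_i}$ by $\chi_i$ changes each term by at most $C$. Fix $o\in\mh$ and let
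\[
G_i(p)=\int_{[o,p]}\chi_i\,dh,\qquad\text{so that }|G_i|\le2\varrho .
\]
A geodesic triangle has area at most $\pi$. By the Stokes formula,
\[
\Big|\int_{[p_i,p_{i+1}]}\chi_i\,dh-G_i(p_{i+1})+G_i(p_i)\Big|\le\pi .
\]
The balls are nested, so $d(z_i,z_{i+1})\le\varrho_i-\varrho_{i+1}$. Thus $\chi_i=\chi_{i+1}$ outside the region $2\varrho_{i+1}-\varrho_i-1\le d(\cdot,z_i)\le\varrho_i$. By \eqref{cross},
\[
|G_{i+1}-G_i|\le C(1+\varrho_i-\varrho_{i+1}).
\]
Summation by parts concludes the proof.
\end{proof}

Given a positive orthonormal basis $(e,e')$ of $\mr^2$, we identify $\mh$ with the upper half-plane. The point $z=x+iy$ corresponds to the matrix $H_z$ with rows $y^{-1/2}(e-xe')$ and $y^{1/2}e'$. The identity corresponds to $i$. Right multiplication by $Q$ is the M\"obius map $z\mapsto Q^{-1}z$, where $Q$ is written in the basis $(e,e')$. Parametrizing directions by $\pm(\theta e+e')$, we find
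\begin{equation}\label{poisson}
h_f(z)=\frac1{2\pi}\int_\mr g(\theta)\Big(\operatorname{Re}\frac1{\theta-z}-\frac\theta{1+\theta^2}\Big)d\theta,\qquad|g|\le Can.
\end{equation}
Here $g(\theta)$ is the integral of $f(y)\,d|y|/|y|$ over the two corresponding radial segments of $\mc A$.

The increment of $h_f$ between two points can be as large as $an$ times their distance. After a small random translation it is only of order $an$.

\begin{lemma}\label{average}
Let $|z_1|,|z_2|\le3\varsigma$, and let $\Gamma$ be a centred real Gaussian variable of variance $\varsigma^2$. Then
\[
\EE|h_f(z_2-\Gamma)-h_f(z_1-\Gamma)|\le Can .
\]
\end{lemma}

\begin{proof}
By \eqref{poisson}, $h_f(z_2-t)-h_f(z_1-t)=\frac1{2\pi}\int g(\theta)k(\theta+t)\,d\theta$, where
\[
k(\theta)=\operatorname{Re}\big[(\theta-z_2)^{-1}-(\theta-z_1)^{-1}\big].
\]
This is a difference of two conjugate Poisson kernels, so $|\hat k|\le C$. Also $|k(\theta)|\le C\varsigma/\theta^2$ for $|\theta|\ge6\varsigma$.

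Let $t$ range in an interval $I$ of length $\varsigma$. By the Plancherel theorem, the part of $g$ within distance $6\varsigma$ of $-I$ contributes a function of $L^2$ norm at most $Can\sqrt\varsigma$. The rest of $g$ contributes at most $Can$ pointwise. So the mean over $I$ of the absolute value of the increment is at most $Can$. Sum over a partition of $\mr$ into such intervals, against the Gaussian density.
\end{proof}

\section{The stochastic part}\label{sec:sto}

In this section we prove Theorem \ref{strain}. The datum $\xi_0$ and the point $x$ are deterministic, $(\mc F_t)$ is the Brownian filtration, and $s$ is large. We set
\begin{gather*}
\lambda=\log s,\qquad S=as,\qquad m=\lambda^2,\qquad n=\lambda^3,\qquad N=\lceil\sqrt\lambda\,\rceil,\\
\tau_0=\frac{\lambda}{100\,C_0S},\qquad t_i=i\tau_0,\qquad\tau=t_N .
\end{gather*}
Here $C_0\ge1$ is the absolute constant in \eqref{path} below. Recall that $1\le a\le\lambda^2$, and note that $S\tau$ is comparable to $\lambda^{3/2}$. Until Section \ref{sec:end} we work on the interval $[0,\tau]$.

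We say that a statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-10s}$. In each of our uses, the number $10$ can be increased by changing constants. So unions of polynomially many (in $s$) exceptional events are harmless.

\subsection{Removing the small shells}

\begin{lemma}\label{compare}
Let $e^{-2s}\le r\le1/2$ and $T\ge1/S$. Let $\Phi,\Phi'$ be the Euler flows with the same datum $\xi_0$, driven by two sets of shells which differ only in shells with $\rho_j\le r$. Let $u,u'$ be their velocities. Then, for all $x,x'$,
\begin{align*}
\Big\|\sup_{t\le T}|\Phi_t(x)-\Phi'_t(x')|\Big\|_{L^s(\Omega)}&\le e^{CST}(r+|x-x'|),\\
\Big\|\sup_{t\le T}\|u_t-u'_t\|_{L^\infty}\Big\|_{L^s(\Omega)}&\le Se^{CST}r .
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{kernel},
\[
|K^r(y)-K^r(y')|\le C|y-y'|\big((r+|y|)^{-2}+(r+|y'|)^{-2}\big).
\]
The function $(r+|y|)^{-2}$ has norm at most $Cs$ in $L^{s/(s-1)}(\mt^2)$. We have $u_t=\int K(\cdot-\Phi_t(y))\xi_0(y)\,dy$, and similarly for $u'_t$. Since the flows preserve the measure, the H\"older inequality gives
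\begin{equation}\label{udiff}
\|u_t-u'_t\|_{L^\infty}\le Car+CS\|\Phi_t-\Phi'_t\|_{L^s(\mt^2)} .
\end{equation}
By \eqref{u1}, we also have $|u(y)-u(y')|\le Car+CS|y-y'|$.

Let $\zeta(t)=r+\sup_x\|\sup_{t'\le t}|\Phi_{t'}(x)-\Phi'_{t'}(x)|\|_{L^s(\Omega)}$. The Burkholder inequality in $L^s$ has constant $C\sqrt s$. It gives
\[
\zeta(t+b)\le\zeta(t)+C(Sb+\sqrt{sb})\,\zeta(t+b).
\]
So $\zeta$ at most doubles in time $c/S$. This proves the first bound for $x=x'$, and the second follows from \eqref{udiff}. The same argument then gives the first bound for $x\ne x'$.
\end{proof}

For $T=\tau$, the Markov inequality turns these two bounds into $e^{m/100}(r+|x-x'|)$ and $e^{m/100}r$, w.o.p.

Let $j_*\le j\le J$ be the indices for which $s/\lambda\le\log k_j\le s$. There are at most $Cs/n$ of them. They satisfy
\begin{equation}\label{shells}
cn\le\log(k_{j}/k_{j-1})\le Cn,\qquad c\lambda/s\le\eps_j^2\le C\lambda^2/s .
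\end{equation}
Let $\xi^{(j)},u^{(j)}$ be the solution driven only by the shells of index at most $j$, and let $X^{(j)}$ be its trajectory starting from $x$. Define
\begin{gather*}
R_j=e^m\rho_j,\qquad \mc A_j=\{R_{j+1}<|y|<e^{-m}\rho_j\},\\
L_j=\nabla(u^{(j-1)})^{R_j}(X^{(j-1)}),\qquad M_j=\int_{\mc A_j}\mathsf m(y)\,\xi^{(j)}(X^{(j)}+y)\,dy,\\
\Pi_j=\int_0^\tau L_j:M_j\,dt .
\end{gather*}
Let $\mc G_j$ be the $\sigma$-algebra generated by the whole paths of the shells of index less than $j$. Then $L_j$ is $\mc G_j$-measurable and $\Pi_j$ is $\mc G_{j+1}$-measurable. We write $\EE_j$ and $\PP_j$ for conditioning on $\mc G_j$. By Lemma \ref{compare} and \eqref{u1}, w.o.p.
\begin{equation}\label{Lclose}
\sup_{t\le\tau}\big|\nabla(u^{(j)})^{R_j}(X^{(j)})-L_j\big|\le e^{-0.9m}.
\end{equation}

The trivial bound is $|\Pi_j|\le Can\lambda^{3/2}$. Our goal is the following improvement.

\begin{proposition}\label{block}
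For $j_*\le j<J$ there is an event $\Omega_j\in\mc G_j$, with $\PP(\Omega_j^c)\le e^{-s}$, on which
\[
\EE_j|\Pi_j|\le Can\lambda\log\lambda .
\]
\end{proposition}

Until this is proved, we fix $j$. We write $\xi,u,\Phi,X$ for the objects driven by the shells up to $j$, and $X'=X^{(j-1)}$. We drop the index from $L_j,M_j,R_j,\mc A_j$.

\subsection{The linear stochastic equation}

Let $\sum^{\rm out}$ denote the sum over the shells of index less than $j$. Define $A_t$ by
\[
dA=LA\,dt+\sum\nolimits^{\rm out}D\sigma_q(X')A\,dW^q,\qquad A_0=I .
\]
Since $(D\sigma_q)^2=0$, we have $A_t\in SL_2(\mr)$ and
\[
d(A^{-1})=-A^{-1}\Big(L\,dt+\sum\nolimits^{\rm out}D\sigma_q(X')\,dW^q\Big).
\]
The path $\gamma_t=[A_t]\in\mh$ is $\mc G_j$-measurable.

The process $t\mapsto\log|A_tA_{t'}^{-1}|$ has drift bounded by $CS$, and its bracket grows at a bounded rate. Apply the exponential inequality on consecutive intervals of length $1/S$. We get an absolute constant $C_0$ such that, w.o.p.,
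\begin{equation}\label{path}
|A_tA_{t'}^{-1}|\le\exp\big(C_0(1+S|t-t'|)\big),\qquad t,t'\le\tau .
\end{equation}
On this event $|A_t|\le e^{m/100}$, and
\begin{equation}\label{piece}
|A_tA_{t'}^{-1}|\le Cs^{0.01},\qquad e^{d(\gamma_t,\gamma_{t'})}\le Cs^{0.02}\qquad\text{if }|t-t'|\le\tau_0 .
\end{equation}

We now compare the relative motion of the particles with $A_t$. Fix a starting time $t_l$. For a \emph{label} $y$ in
\[
D=\{e^{-m}\rho_{j+1}\le|y|\le e^{2m}\rho_j\},
\]
let $Y_t(y)=\Phi_{t_l,t}(X_{t_l}+y)-X_t$. The same formula defines a measure-preserving map $Y_t$ of the whole plane. Put
\[
v(t,Y)=u_t(X_t+Y)-u_t(X_t)-\nabla u_t^R(X_t)Y .
\]
By \eqref{u3} and \eqref{shells},
\begin{equation}\label{vbound}
|v(t,Y)|\le Can\,r\qquad\text{if }|Y|\le r\text{ and }e^{-2m}\rho_{j+1}\le r\le e^{3m}\rho_j .
\end{equation}
The It\^o formula gives
\begin{equation}\label{relative}
d(A^{-1}Y)=A^{-1}v(t,Y)\,dt+\sum_{q\in[j]}A^{-1}\big(\sigma_q(X+Y)-\sigma_q(X)\big)\,dW^q+d\mc R,
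\end{equation}
where $\mc R_{t_l}=0$. With $g_q=\sigma_q(X+Y)-\sigma_q(X)-D\sigma_q(X')Y$, the remainder is
\[
d\mc R=A^{-1}\Big[(\nabla u^R(X)-L)Y\,dt+\sum\nolimits^{\rm out}\big(g_q\,dW^q-D\sigma_q(X')g_q\,dt\big)\Big].
\]

We have $(\sum^{\rm out}|g_q|^2)^{1/2}\le Ck_{j-1}(|Y|+|X-X'|)|Y|$, and $k_{j-1}\rho_j\le e^{-cn}$. By Lemma \ref{compare}, w.o.p.\ $|Y_t|\le2e^{m/100}|y|$ and $|X_t-X'_t|\le e^{m/100}\rho_j$ for all $t$. Stop the process when one of these bounds, or \eqref{Lclose}, or the bound $|A_t|\le e^{m/100}$ fails. The exponential inequality then shows that, for each $y\in D$, w.o.p.
\begin{equation}\label{regular}
\sup_{t_l\le t\le\tau}|\mc R_t|\le e^{-m/2}|y| .
\end{equation}
A label satisfying \eqref{regular} is called \emph{regular}.

Let $\Omega_j$ be the event on which \eqref{path} holds and, for each $l$, the $\EE_j$-expectation of the measure of the irregular labels is at most $e^{-5s}$. By the Fubini theorem and the Markov inequality, $\PP(\Omega_j^c)\le e^{-2s}$.

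From now on we argue on $\Omega_j$, under $\PP_j$. The path $A$ is then frozen. The $W^q$ with $q\in[j]$ remain Brownian motions for the filtration $\mc G_j\vee\mc F_t$.

\subsection{The vorticity in the deformed frame}

Let $f_t(y)=\xi_t(X_t+A_ty)$. Write $\alpha_t=\alpha_{f_t}$ and $h_t=h_{f_t}$, for the annulus $\mc A=\mc A_j$. Then
\begin{equation}\label{oneform}
L:M=\alpha_t(LA_t).
\end{equation}
For $l\le i$ and $z\in\mh$, define
\[
\mc N_{l,i}(z)=\int_{t_l}^{t_i}\cosh d(z,\gamma_t)\,dt .
\]
The first lemma says that the form does not change at points where this quantity is small.

\begin{lemma}\label{frozen}
Let $l<i$ and $t\in[t_l,t_i]$. Let $z=[H]$ be $\mc G_j$-measurable, with $|H|\le e^{m/20}$. Then
\[
\EE_j|\alpha_t(z)-\alpha_{t_l}(z)|\le Can\big(\lambda^{-1}+\lambda^5\mc N_{l,i}(z)\big).
\]
\end{lemma}

\begin{proof}
For $\zeta\in\mr^2$ let $y=A_{t_l}H^{-1}\zeta$ and $\Psi_t(\zeta)=HA_t^{-1}Y_t(y)$. The map $\Psi_t$ preserves the measure, and
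\[
\mc M_{f_t}(H)=\int f_{t_l}(H^{-1}\zeta)\,\mu(\Psi_t(\zeta))\,d\zeta .
\]
By Lemma \ref{scheffe},
\begin{equation}\label{sch}
|\mc M_{f_t}(H)-\mc M_{f_{t_l}}(H)|\le Ca+Ca\int_{\mc A}\min\Big\{1,\frac{|\Psi_t(\zeta)-\zeta|}{|\zeta|}\Big\}\frac{d\zeta}{|\zeta|^2}.
\end{equation}
For $\zeta\in\mc A$ we have $y\in D$. The irregular labels contribute at most $Cae^{-3s}$ to the expectation.

Stop $\Psi_t(\zeta)$ when its distance from $\zeta$ reaches $|\zeta|$. Put $w_t=\cosh d(z,\gamma_t)$. Before the stopping time, $|Y_t|\le C\sqrt{w_t}\,|\zeta|$. Multiply \eqref{relative} by $H$ and use \eqref{vbound}. The drift is at most $Can\,w_t|\zeta|$, and the bracket of the martingale grows at rate at most $C\eps_j^2w_t^2|\zeta|^2$. Hence the minimum in \eqref{sch}, restricted to the event that $y$ is regular, has conditional expectation at most
\[
Can\,\mc N_{l,i}(z)+C\eps_j\Big(\int_{t_l}^{t_i}w_t^2\,dt\Big)^{1/2}+e^{-m/4}.
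\]
By \eqref{path}, $w_t$ changes by a bounded factor in time $1/S$. So $\sup w_t\le CS\mc N_{l,i}(z)$. Since $an\le\lambda^5$ and $\eps_j\sqrt S\le C\lambda^2$, the lemma follows.
\end{proof}

The second lemma isolates the effect of the $j$-th shell during one interval $[t_l,t_{l+1}]$. We may replace $A_t$ by $A_tA_{t_l}^{-1}$ and $f_t$ by $f_t\circ A_{t_l}^{-1}$. This moves the path and the forms $\alpha_t$ by the same isometry of $\mh$, and it changes the bound in \eqref{regular} to $e^{-m/3}|y|$. We refer to this as \emph{normalizing at $t_l$}.

By L\'evy's characterization,
\[
\sum_{q\in[j]}D\sigma_q(X)\,dW^q=d\beta:=\eps_j\big(e_1\otimes e_2\,d\beta^1+e_2\otimes e_1\,d\beta^2\big),
\]
where $(\beta^1,\beta^2)$ is a planar Brownian motion for $\mc G_j\vee\mc F_t$. After normalizing at $t_l$, put
\[
\Xi=\int_{t_l}^{t_{l+1}}A^{-1}\,d\beta\,A .
\]
Conditionally on $\mc G_j\vee\mc F_{t_l}$, this traceless matrix is centred Gaussian.

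\begin{lemma}\label{tilt}
Normalize at $t_l$. There is a $\mc G_j\vee\mc F_{t_l}$-measurable function $\hat f$, with $|\hat f|\le a$, such that the following holds outside an event of $\PP_j$-probability at most $1/s$. We have $|\Xi|\le s^{-0.9}$, and
\[
\big|\mc M_{f_{t_{l+1}}}(H)-\mc M_{\hat f}(He^\Xi)\big|\le Ca\qquad\text{whenever }|H|^2\le s^{1.1}.
\]
\end{lemma}

\begin{proof}
Write $f=f_{t_l}$ and $\eta_t=A_t^{-1}Y_t$. Times range in $[t_l,t_{l+1}]$, so $|A_t|\le Cs^{0.01}$. We call a set of labels \emph{negligible} if its measure is at most $Ce^{-2m}\rho_{j+1}^2$.

Suppose that a property fails with $\PP_j$-probability at most $\exp(-s^{0.1})$ for each label in $D$. Then, outside an event of $\PP_j$-probability $s^{-2}$, it holds for all labels in $D$ except a negligible set. The irregular labels also form a negligible set, outside such an event.

\textbf{First step: the displacement is small.}
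Stop $\eta_t(y)$ when its distance from $y$ reaches $s^{-0.9}|y|$. Up to that time, the integral of the drift in \eqref{relative} is at most
\[
Can\tau_0s^{0.02}|y|\le s^{-0.97}|y| .
\]
The bracket of the martingale is at most $C\eps_j^2\tau_0s^{0.04}|y|^2\le s^{-1.95}|y|^2$. By the exponential inequality, we may assume that
\begin{equation}\label{small}
\sup_t|\eta_t(y)-y|<s^{-0.9}|y|
\end{equation}
for all $y\in D$ outside a negligible set. In the same way we may assume that $|\Xi|\le s^{-0.9}$.

\textbf{Second step: the drift hardly depends on the shell.}
Let $\bar\xi_t$ be the periodic function which equals $f\circ A_t^{-1}$ on $[-\pi,\pi)^2$. Put $\bar u=K*\bar\xi$ and
\[
\bar v(t,Y)=\bar u_t(Y)-\bar u_t(0)-\nabla\bar u_t^R(0)Y .
\]
This field is divergence-free and $\mc G_j\vee\mc F_{t_l}$-measurable. We claim that
\begin{equation}\label{vvbar}
|v(t,Y)-\bar v(t,Y)|\le s^{-1/4}|Y|\qquad\text{for }\rho_{j+1}\le|Y|\le\rho_j .
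\end{equation}

Let $r=s^{-0.3}|Y|$. Let $\chi$ be a smooth cutoff, equal to $1$ on $|Y'|\le2R$ and to $0$ on $|Y'|\ge3R$, with $|\nabla\chi|\le C/R$. Define
\[
k(Y')=\chi(Y')\big[K^r(Y-Y')-K^r(-Y')-\nabla K^R(-Y')Y\big].
\]
By \eqref{kernel}, the expression in brackets is at most $C|Y|^2/|Y'|^3$ for $|Y'|\ge2R$. So, up to errors of size $Ca(r+|Y|^2/R)$,
\[
v(t,Y)=\int f(y)\,k(Y_t(y))\,dy,\qquad\bar v(t,Y)=\int f(y)\,k(A_ty)\,dy .
\]
Moreover $|k|\le C/r$, and
\[
|\nabla k(Y')|\le\begin{cases}C(r+|Y-Y'|)^{-2}+C(r+|Y'|)^{-2},&|Y'|\le2|Y|,\\ C|Y|/|Y'|^3,&|Y'|\ge2|Y|.\end{cases}
\]
Apply Lemma \ref{scheffe} to $k$ and to the map $Y_t\circ A_t^{-1}$. By \eqref{small}, this map moves the points $Y'$ of the support of $k$ by at most $Cs^{-0.88}|Y'|$. The exceptions form a negligible set, in which we include the labels in the inner hole of $D$. Therefore the two integrals differ by at most
\[
Ca\big(ns^{-0.88}|Y|+e^{-2m}\rho_{j+1}^2/r\big).
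\]
This proves \eqref{vvbar}.

\textbf{Third step: the shell acts as a linear map.}
Let $\hat\eta_t$ be the flow of the equation $\dot{\hat\eta}=A^{-1}\bar v(t,A\hat\eta)$, equal to the identity at time $t_l$. The field is divergence-free and log-Lipschitz, with linear growth. So $\hat\eta_t$ is a measure-preserving homeomorphism of the plane. Put $\hat f=f\circ\hat\eta_{t_{l+1}}^{-1}$.

Since $\bar v$ satisfies \eqref{vbound}, both $\hat\eta_t$ and its inverse satisfy \eqref{small} on all of $D$. By \eqref{u1} and \eqref{u2}, we also have
\[
|\bar v(t,Y)-\bar v(t,Y')|\le Can\max\{|Y-Y'|,\rho_{j+1}\}\qquad\text{for }|Y|,|Y'|\le\rho_j .
\]

Let $e^{m/2}\rho_{j+1}\le|y|\le e^{-m/2}\rho_j$. By \eqref{relative},
\begin{align*}
\eta_{t_{l+1}}-\hat\eta_{t_{l+1}}-\Xi y={}&\int A^{-1}\big[v(t,A\eta)-\bar v(t,A\hat\eta)\big]dt+\mc R_{t_{l+1}}\\
&+\sum_{q\in[j]}\int A^{-1}\big[\sigma_q(X+Y)-\sigma_q(X)-D\sigma_q(X)Ay\big]dW^q .
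\end{align*}
Under \eqref{small} and \eqref{vvbar}, the first integral is at most
\[
C\tau_0s^{0.02}(s^{-1/4}+ans^{-0.9})|y|\le s^{-1.22}|y| .
\]
Up to the stopping time of the first step, the stochastic integrand is at most
\[
C\eps_js^{0.01}\big(k_j|Y|^2+|Y-Ay|\big)\le C\eps_js^{-0.88}|y| .
\]
So we may assume that the stochastic integral is at most $s^{-1.5}|y|$, outside a negligible set of labels. Together with $|\Xi|\le s^{-0.9}$, this gives
\[
|\eta_{t_{l+1}}(y)-e^\Xi\hat\eta_{t_{l+1}}(y)|\le s^{-1.2}|y| .
\]

If $|H|^2\le s^{1.1}$, the points $H\eta_{t_{l+1}}(y)$ and $He^\Xi\hat\eta_{t_{l+1}}(y)$ therefore have relative distance at most $Cs^{-0.1}$. The labels that we have considered include all those for which the second point lies in $\mc A$. By Lemma \ref{scheffe}, the two strains differ by at most $Ca(1+ns^{-0.1})\le Ca$.
\end{proof}

\subsection{The estimate for one annulus}

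\begin{proof}[Proof of Proposition \ref{block}]
Let $\ell_i$ be the geodesic segment from $\gamma_{t_i}$ to $\gamma_{t_{i+1}}$, for $0\le i<N$. Its length is at most $\lambda$. All its points $[H]$ satisfy $|H|\le e^{m/100}$, because balls are convex.

\textbf{First step: reduction to geodesic segments.}
Start from \eqref{oneform}. For $t\in[t_i,t_{i+1}]$ we have $\mc N_{i,i+1}(\gamma_t)\le C\tau_0s^{0.02}$. By Lemmas \ref{frozen} and \ref{potential}, replacing $\alpha_t$ by $dh_{t_i}$ changes $\Pi_j$ by a quantity of conditional expectation at most $CanS\tau/\lambda\le Can\lambda$. By the It\^o formula,
\[
\sum_i\int_{t_i}^{t_{i+1}}dh_{t_i}(LA_t)\,dt=\sum_i\int_{\ell_i}dh_{t_i}-\mc I+O(an\tau).
\]
Here $\mc I$ is a stochastic integral against the outer shells, with bracket at most $C(an)^2\tau$ under $\PP$. Thus $|\mc I|\le an\lambda$ w.o.p.

We remove from $\Omega_j$ the event on which $\PP_j(|\mc I|>an\lambda)>e^{-s}$. We still have $\PP(\Omega_j^c)\le e^{-s}$. The remaining exceptional event is handled by the trivial bound on $\Pi_j$. Using Lemma \ref{potential} once more, we obtain
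\begin{equation}\label{reduce}
\EE_j|\Pi_j|\le Can\lambda+\EE_j\Big|\sum_{i=1}^{N-1}\int_{\ell_i}\alpha_{t_i}\Big| .
\end{equation}
The term $i=0$ has been bounded trivially.

Let $\Lambda=\lambda^6$. We classify the points $z\in\ell_i$ as follows. If $\mc N_{0,i}(z)\le1/\Lambda$, we call $z$ \emph{shallow}. Otherwise, let $l<i$ be the largest index with $\mc N_{l,i}(z)>1/\Lambda$. We call $z$ \emph{critical} if $\mc N_{l,i}(z)\le2\Lambda$, and \emph{deep of index $l$} if $\mc N_{l,i}(z)>2\Lambda$. This classification is $\mc G_j$-measurable.

\textbf{Second step: critical and shallow points.}
By \eqref{bary} and \eqref{cross}, the critical points have length at most $C\log\lambda$ for each pair $(i,l)$. Their total contribution to \eqref{reduce} is at most $CanN^2\log\lambda\le Can\lambda\log\lambda$.

The shallow points of $\ell_i$ are those in $\mc C_i=\{\mc N_{0,i}\le1/\Lambda\}$. By \eqref{bary}, the nonempty sets $\mc C_i$ are balls of radius at most $2\lambda$, and they decrease with $i$. On $\mc C_i$, Lemmas \ref{frozen} and \ref{potential} allow us to replace $\alpha_{t_i}$ by $dh_0$, with an expected error $Can/\lambda$ per unit length. By Lemma \ref{cancel}, the shallow points contribute at most $Can(\lambda+N)\le Can\lambda$.

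\textbf{Third step: deep points.}
By \eqref{bary}, the deep points of index $l$ on $\ell_i$ form at most two arcs. There are at most $2N^2\le C\lambda$ arcs in all. So it suffices to prove, for each arc $[z_1,z_2]$, that
\begin{equation}\label{deep}
\EE_j\Big|\int_{[z_1,z_2]}\alpha_{t_i}\Big|\le Can .
\end{equation}
On the arc we have $\mc N_{l+1,i}\le1/\Lambda$ and $\mc N_{l,l+1}\ge\Lambda$. By Lemma \ref{frozen}, we may replace $\alpha_{t_i}$ by $\alpha_{t_{l+1}}$ in \eqref{deep}.

Normalize at $t_l$. By \eqref{piece}, the inequality $\mc N_{l,l+1}\ge\Lambda$ gives the lower bound in
\begin{equation}\label{distance}
s^{0.97}\le e^{d(z,\gamma_{t_l})}\le s^{1.05},\qquad z\in[z_1,z_2].
\end{equation}
This lower bound excludes $i=l+1$. Hence $\mc N_{l+1,l+2}\le1/\Lambda$ on the arc, and \eqref{piece} gives the upper bound.

Choose the basis $(e,e')$ so that $z_1$ lies on the imaginary axis of the half-plane, below the point $\gamma_{t_l}$. By \eqref{distance} and \eqref{piece}, all points of the arc satisfy
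\begin{equation}\label{location}
|z|\le s^{-0.94},\qquad\operatorname{Im}z\ge s^{-1.08}.
\end{equation}

Apply Lemma \ref{tilt} and put $Q=e^\Xi$. The exceptional event contributes at most $Can\lambda/s$. Outside it, Lemma \ref{potential} gives
\[
\int_{[z_1,z_2]}\alpha_{t_{l+1}}=h_{\hat f}(Q^{-1}z_2)-h_{\hat f}(Q^{-1}z_1)+O(am\lambda),
\]
and $am\lambda=an$. Let $\Gamma=e\cdot\Xi e'$. Then
\[
Q^{-1}z=z-\Gamma+O(|\Xi||z|+|\Xi|^2).
\]
By \eqref{location}, the hyperbolic distance between $Q^{-1}z_k$ and $z_k-\Gamma$ is at most $1$, for $k=1,2$. So it remains to bound
\[
\EE_j|h_{\hat f}(z_2-\Gamma)-h_{\hat f}(z_1-\Gamma)| .
\]

Let $w=A_te'$. Then $A_t^{-T}e=-w^\perp$, and
\[
\Gamma=\eps_j\int\big(w_2^2\,d\beta^1-w_1^2\,d\beta^2\big).
\]
Conditionally on $\mc G_j\vee\mc F_{t_l}$, this is a centred Gaussian variable. Its variance satisfies
\[
\varsigma^2\ge\frac{\eps_j^2}2\int_{t_l}^{t_{l+1}}|w|^4dt\ge\frac{\eps_j^2}{2\tau_0}\Big(\int_{t_l}^{t_{l+1}}|w|^2dt\Big)^2 .
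\]
By \eqref{shells}, $\eps_j^2/\tau_0\ge c$. This is where the lower bound on the noise is used.

For $z=x+iy$ on the arc, \eqref{piece} and \eqref{location} give
\[
2\cosh d(z,\gamma_t)=y^{-1}|A_t^{-T}(e-xe')|^2+y|A_t^{-T}e'|^2\le C|w|^2/y .
\]
Since $\mc N_{l,l+1}(z)\ge\Lambda$, we get $\varsigma\ge c\Lambda y\ge y$. Thus the whole arc has height at most $\varsigma$. A geodesic arc of height at most $\varsigma$ has horizontal extent at most $2\varsigma$, so $|z_1|,|z_2|\le3\varsigma$. Lemma \ref{average}, applied conditionally on $\mc G_j\vee\mc F_{t_l}$, proves \eqref{deep}.
\end{proof}

\subsection{Summation over annuli and times}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{strain}]
Now $u$ and $\Phi$ refer again to the full noise. By \eqref{u2} and \eqref{Lclose}, w.o.p.
\[
L_{j+1}-L_j=M_j+O(am)\qquad\text{for }j_*\le j<J .
\]
We have $|L_j|\le CS$, $|M_j|\le Can$ and $|L_{j_*}|\le CS/\lambda$. Expand the squares and sum over the at most $Cs/n$ indices. This gives
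\[
\int_0^\tau|L_J|^2dt\le2\sum_{j_*\le j<J}\Pi_j+CS^2\tau/\lambda .
\]

The variables $\Pi_j1_{\Omega_j}$ are $\mc G_{j+1}$-measurable and bounded by $Can\lambda^{3/2}$. By Proposition \ref{block} and the Azuma--Hoeffding inequality,
\[
\sum_j\Pi_j\le CS\lambda\log\lambda
\]
outside an event of probability $\exp(-cs/\lambda^4)$. By Lemma \ref{compare} and \eqref{u2}, w.o.p.\ $L_J$ differs from $\nabla u^r(\Phi_t(x))$, with $r=e^{-s}$, by at most $Can$. Recall that $S\tau$ is comparable to $\lambda^{3/2}$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{window}
\PP\Big(\int_0^\tau|\nabla u^r_t(\Phi_t(x))|\,dt>CS\tau\lambda^{-1/4}\sqrt{\log\lambda}\Big)\le\exp(-cs/\lambda^4).
\end{equation}

This estimate is uniform in $\xi_0$ and $x$. So it holds on each interval $[k\tau,(k+1)\tau]$, conditionally on the past. The interval $[0,T]$ contains $k_T=\lfloor T/\tau\rfloor\ge\lambda^6$ such intervals. The probability that the bound in \eqref{window} fails on more than $\lambda^{-1/4}k_T$ of them is at most
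\[
2^{k_T}\exp(-ck_Ts\lambda^{-17/4})\le e^{-s\lambda}.
\]
On the intervals where it fails, and on the last incomplete one, we use $|\nabla u^r|\le CS$. The resulting time average is at most $CS\lambda^{-1/4}\sqrt{\log\lambda}\le S\lambda^{-1/5}$.
\end{proof}

\section{The stochastic Euler flow}\label{sec:flow}

\begin{proof}[Proof of Theorem \ref{flow}]
Let $a=\max\{1,\|\xi_0\|_{L^\infty}\}$. Fix $x,x'$ with $|x-x'|=r=e^{-s}$ and $s$ large. Put
\[
d_t=\big|\log\big(|\Phi_t(x')-\Phi_t(x)|/r\big)\big| .
\]
Apply the It\^o formula to the logarithm of the distance, and use \eqref{u3}. As long as the distance is positive,
\[
d_t\le\int_0^T|\nabla u^r_{t'}(\Phi_{t'}(x))|\,dt'+Ca\int_0^t(1+d_{t'})\,dt'+\sup|M|,
\]
where $M$ is a martingale with bracket at most $CT$. By the Gronwall lemma, the distance never vanishes. By Theorem \ref{strain} and the exponential inequality,
\begin{equation}\label{pair}
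\PP\Big(\sup_{t\le T}d_t>C_Ts(\log s)^{-1/5}\Big)\le2e^{-s\log s}.
\end{equation}

Let $\mc D_k=2\pi2^{-k}\mathbb Z^2$. Modulo periods, there are at most $C2^{12k}$ pairs in $\mc D_{3k}$ whose distance lies in $[2^{-k-2},2^{-k+5}]$. By \eqref{pair} and the Borel--Cantelli lemma, almost surely all these pairs satisfy the required estimate for all large $k$. They include the neighbouring points of $\mc D_k$. Dyadic chaining and the continuity of the flow give the upper bound on $|\Phi_t(x)-\Phi_t(x')|$ for all sufficiently close points, with a larger $C_T$.

For the lower bound, let $2^{-k}\le|x-x'|\le2^{-k+1}$. Replace $x$ and $x'$ by nearest points of $\mc D_{3k}$. By the upper bound, this moves their images by at most $2^{-2k}$, which does not affect the estimate.

Thus $\Phi_t$ is locally injective, hence a covering map of $\mt^2$. Being homotopic to the identity, it is a homeomorphism. The H\"older bounds follow from the local estimate and compactness.
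\end{proof}

\begin{proof}[Proof of Corollary \ref{noloss}]
We have $\xi_t=\xi_0\circ\Phi_t^{-1}$. For every $\eps>0$, there is a random $c_\eps>0$ such that $|\Phi_t(x)-\Phi_t(x')|\ge c_\eps|x-x'|^{1+\eps}$ on $\mt^2$, for $t\le T$. Change variables by $\Phi_t$ in the Gagliardo seminorm, or in the H\"older seminorm if $p=\infty$.
\end{proof}

\section{The stochastic Euler vorticity equation}\label{sec:vort}

We keep the notation $\lambda=\log s$ and $S=as$, and put $\delta=\lambda^{-1/5}$. We first prove a stability estimate with growth rate $\delta S$. The classical rate is $S$.

Theorem \ref{strain} controls the strain along each trajectory. However, the pressure passes errors from one trajectory to another, and different trajectories may be strained at different times. We handle this with a Muckenhoupt weight.

\begin{proposition}\label{stable}
Let $s$ be large and $1\le a\le\lambda^2$. Let $\xi$ be a solution with $|\xi|\le a$. Let $\xi'$ be a $\my$-solution with $\|\xi'_t1_{\{|\xi'_t|>a\}}\|_{L^4}\le e^{-s}$ for all $t$. Their data may be random and measurable at time $0$. Then
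\[
\EE\|u'_t-u_t\|_{L^2}^2\le\exp(6\delta St+\lambda^8)\big(\EE\|u'_0-u_0\|_{L^2}^2+e^{-2s}\big).
\]
\end{proposition}

\begin{proof}
Put $r=e^{-s}$, $T_1=\lambda^8/S$ and $z=u'-u$. It is enough to prove that
\begin{equation}\label{onestep}
\EE\|z_t\|_{L^2}^2\le e^{5\delta ST_1}\big(\EE\|z_0\|_{L^2}^2+r^2\big),\qquad t\le T_1,
\end{equation}
and to iterate.

Let $\sum'$ denote the sum over the shells with $\rho_j\ge r$, and let $\nu'=\sum'\eps_j^2\rho_j^2$. Then $\nu-\nu'\le Cr^2$. Let $\phi_t$ be the flow of
\[
d\phi=u^r(\phi)\,dt+\sum\nolimits'\sigma_q(\phi)\,dW^q .
\]
The coefficients are smooth in space and divergence-free. So $\phi_t$ is a flow of smooth measure-preserving diffeomorphisms, see \cite[Chapter 4]{Ku}.

\textbf{First step: a Lagrangian formula for the difference.}
Let $\theta$ be $\xi'-\xi$ minus its mean, which is constant in time. Then $z=K*\theta$, $\|\theta\|_{L^4}\le Ca$, and
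\[
d\theta+\diverg(u\theta+z\xi')\,dt+\sum_q\diverg(\sigma_q\theta)\,dW^q=\tfrac\nu2\Delta\theta\,dt .
\]
Put $g_q=(\sigma_q\theta)^r-\sigma_q\theta^r$ for the shells with $\rho_j\ge r$, and $g_q=(\sigma_q\theta)^r$ for the others. Then $\sum_q\|g_q\|_{L^2}^2\le Ca^2r^2$. The It\^o--Wentzell formula gives
\begin{equation}\label{wentzell}
d(\theta^r\circ\phi)=-(\diverg F)\circ\phi\,dt-\sum_q(\diverg g_q)\circ\phi\,dW^q,
\end{equation}
where
\[
F=(z\xi')^r+\big[(u\theta)^r-u^r\theta^r\big]+\sum\nolimits'\sigma_q\diverg g_q-\tfrac12(\nu-\nu')\nabla\theta^r .
\]

The commutator in brackets has $L^2$ norm at most $Cr\|\nabla u\|_{L^4}\|\theta\|_{L^4}\le Ca^2r$. The same bound holds for $(z\xi')^r-z^r(\xi')^r$. Let $\mc Q(x-y)=\sum'\sigma_q(x)\otimes\sigma_q(y)$. Then
\[
\sum\nolimits'\sigma_q\diverg g_q=\big((\mc Q-\mc Q(0))\nabla\varphi_r\big)*\theta,\qquad|\mc Q(y)-\mc Q(0)|\le C|y|^2 .
\]
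So the last two terms of $F$ have $L^2$ norm at most $Car$. Using the assumption on $\xi'$, we conclude that
\begin{equation}\label{Fbound}
|F|\le a|z^r|+F_1,\qquad\|F_1\|_{L^2}\le Ca^2r .
\end{equation}

Define $Z_0=\nabla\Delta^{-1}\theta_0^r$ and
\[
Z_t=D\phi_t\Big[Z_0-\int_0^t(D\phi)^{-1}F(\phi)\,dt'-\sum_q\int_0^t(D\phi)^{-1}g_q(\phi)\,dW^q\Big].
\]
For every smooth field $G$ we have $\diverg((D\phi)^{-1}G(\phi))=(\diverg G)\circ\phi$. Hence \eqref{wentzell} gives $\theta^r_t=\diverg(Z_t\circ\phi_t^{-1})$. That is,
\begin{equation}\label{zrep}
z_t^r=\mc T(Z_t\circ\phi_t^{-1}),\qquad\mc T=\nabla^\perp\Delta^{-1}\diverg .
\end{equation}
With all coefficients evaluated at $\phi$, the process $Z$ solves
\begin{equation}\label{Zeq}
dZ=\Big(\nabla u^rZ-F-\sum\nolimits'D\sigma_q\,g_q\Big)dt+\sum\nolimits'D\sigma_qZ\,dW^q-\sum_qg_q\,dW^q .
\end{equation}

\textbf{Second step: the weight.}
Let $V_t(x)=|\nabla u^r_t(\phi_t(x))|$. Let $\vartheta$ be the first time at which
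\[
\|D\phi_t\|_{L^\infty}\ge\exp(\lambda^9)\qquad\text{or}\qquad\sup_x\int_0^tV_{t'}(x)\,dt'\ge2\delta ST_1 .
\]
We claim that $\PP(\vartheta\le T_1)\le e^{-3s}$.

Apply the argument of Lemma \ref{compare} to $\phi-\Phi$ and to the linear equations for $D\phi$ and $D^2\phi$, using \eqref{u1}. For $D\phi$ we also use it in $L^{2s}(\Omega)$. For every $x$ we get
\[
\Big\|\sup_{t\le T_1}\Big(r^{-1}|\phi_t(x)-\Phi_t(x)|+|D\phi_t(x)|+r|D^2\phi_t(x)|\Big)\Big\|_{L^s(\Omega)}\le e^{C\lambda^8}.
\]
Since $r^{-2/s}=e^2$, the Morrey inequality on discs of radius $r$ gives $\|G\|_{L^\infty}\le C(\|G\|_{L^s}+r\|\nabla G\|_{L^s})$. So w.o.p.
\[
\sup_{t\le T_1}\|D\phi_t\|_{L^\infty}\le e^{C\lambda^8}.
\]

For a fixed $x$, w.o.p.\ $|\phi_t(x)-\Phi_t(x)|\le re^{C\lambda^8}$ on $[0,T_1]$. Then, by \eqref{u1} and \eqref{u2}, $V_t(x)$ differs from $|\nabla u^r_t(\Phi_t(x))|$ by at most $Ca\lambda^8$. By Theorem \ref{strain}, w.o.p.
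\[
\int_0^{T_1}V_t(x)\,dt\le\tfrac32\delta ST_1 .
\]
Take a union bound over a grid of mesh $r^2$, which has $Ce^{4s}$ points. The Lipschitz constant of $V_t$ is at most $Car^{-1}e^{C\lambda^8}$, so the bound extends from the grid to all points. The claim follows.

Put
\[
w_t=\exp\Big(-2\int_0^tV_{t'}\,dt'\Big),\qquad\tilde w_t=w_t\circ\phi_t^{-1}.
\]
For $t'\le t\le\vartheta\wedge T_1$, the map $\phi_{t'}\circ\phi_t^{-1}$ preserves the measure and has Lipschitz constant at most $\exp(2\lambda^9)$. Also $\|\nabla u^r\|_{BMO}\le Ca$. By Lemma \ref{bmo},
\[
\|\log\tilde w_t\|_{BMO}\le CaT_1\lambda^9=C\lambda^{17}/s,
\]
which tends to zero. By the John--Nirenberg inequality, $\tilde w_t$ is an $A_2$ weight with bounded constant. Calder\'on--Zygmund operators are bounded on $L^2$ with respect to an $A_2$ weight, with a norm controlled by its $A_2$ constant \cite{CF}. So \eqref{zrep} gives
\begin{equation}\label{weighted}
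\int w_t|z^r_t\circ\phi_t|^2dx\le C\int w_t|Z_t|^2dx,\qquad t\le\vartheta\wedge T_1 .
\end{equation}

\textbf{Third step: the energy estimate.}
Apply the It\^o formula to $\mc E_t=\int w_t|Z_t|^2dx$, using \eqref{Zeq}. The derivative of the weight absorbs the term $\nabla u^rZ$. By \eqref{Fbound}, \eqref{weighted} and $w\le1$, up to time $\vartheta\wedge T_1$ we have
\[
d\mc E\le C(a\,\mc E+a^4r^2)\,dt+d(\text{local martingale}).
\]
Since $aT_1\le1$ and $\mc E_0\le\|z_0\|_{L^2}^2$, it follows that
\[
\EE\,\mc E_{t\wedge\vartheta}\le C\big(\EE\|z_0\|_{L^2}^2+a^4r^2\big).
\]
On $\{\vartheta>T_1\}$ we have $w_t\ge e^{-4\delta ST_1}$, and hence
\[
\|z_t\|_{L^2}^2\le Ce^{4\delta ST_1}\mc E_t+Ca^2r^2 .
\]
On the complementary event we use $\|z_t\|_{L^2}\le Ca$. Since $e^{\delta ST_1}$ is much larger than $a^4$, this proves \eqref{onestep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vort}]
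Let $\xi^1,\xi^2$ be two $\my$-solutions with $\|\xi^i_t\|_\my\le M$, where $M\ge1$. For large $s$ put $a=e^5M\lambda^{6/5}$. Then $a\le\lambda^2$, and
\[
\|\xi^i_t1_{\{|\xi^i_t|>a\}}\|_{L^4}\le a\big(\|\xi^i_t\|_{L^s}/a\big)^{s/4}\le e^{-s}.
\]

Suppose that $\EE\|u^1_{t_0}-u^2_{t_0}\|_{L^2}^2\le e^{-2s}$ at some time $t_0$. Let $\xi$ be the bounded solution which starts at time $t_0$ from $\xi^1_{t_0}1_{\{|\xi^1_{t_0}|\le a\}}$. Then $\EE\|u^i_{t_0}-u_{t_0}\|_{L^2}^2\le Ce^{-2s}$ for $i=1,2$. Apply Proposition \ref{stable} to both pairs $(\xi,\xi^i)$. Since $\delta S=e^5Ms\lambda$, we obtain
\[
\EE\|u^1_t-u^2_t\|_{L^2}^2\le Ce^{s/2+\lambda^8-2s}\le e^{-s}\qquad\text{for }0\le t-t_0\le\frac1{12e^5M\log s}.
\]
Thus the hypothesis holds again at the end of this interval, with $s/2$ in place of $s$.

Apply this successively with $s=2^k,2^{k-1},\dots,2^{k_0}$, where $k_0$ is large. The total time covered is at least $cM^{-1}\sum_{i=k_0}^k1/i$. For $k$ large enough, depending on $k_0$, $M$ and $T$, it exceeds $T$. Therefore
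\begin{equation}\label{continuity}
\|u^1_0-u^2_0\|_{L^2}\le\exp(-2^k)\quad\Longrightarrow\quad\sup_{t\le T}\EE\|u^1_t-u^2_t\|_{L^2}^2\le\exp(-2^{k_0}).
\end{equation}
Since $k_0$ is arbitrary and the mean of the vorticity is conserved, \eqref{continuity} proves uniqueness.

For existence, let $\xi^k$ be the bounded solution with datum $\xi_01_{\{|\xi_0|\le k\}}$. It is adapted to the Brownian filtration, and $\|\xi^k_t\|_\my\le\|\xi_0\|_\my$. By \eqref{continuity}, the velocities form a Cauchy sequence in $C([0,T];L^2(\Omega\times\mt^2))$. The vorticities converge weakly and keep the bound in $\my$. Thus we can pass to the limit in each term of \eqref{weak}. The integrals in \eqref{weak} have continuous paths, so the limit has a weakly continuous modification. This is the required solution, and \eqref{continuity} gives the continuous dependence on the datum.
\end{proof}

\appendix

\section{Two useful inequalities}

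The first is a quantitative form of Scheff\'e's lemma. It allows us to ignore particles which enter the support of a kernel from far away.

\begin{lemma}\label{scheffe}
Let $\Psi:\mr^2\to\mr^2$ preserve the Lebesgue measure, and let $k\in L^1(\mr^2)$ be real valued. Then
\[
\|k\circ\Psi-k\|_{L^1}\le2\int\min\{|k|,|k\circ\Psi-k|\}\,dy .
\]
For vector or matrix valued $k$, the same holds with a larger constant. In particular, for $\mu=\mathsf m1_{\mc A}$,
\[
\|\mu\circ\Psi-\mu\|_{L^1}\le C+C\int_{\mc A}\min\Big\{1,\frac{|\Psi(y)-y|}{|y|}\Big\}\frac{dy}{|y|^2}.
\]
\end{lemma}

\begin{proof}
If $k\ge0$, then $k$ and $k\circ\Psi$ have the same integral. So $\|k\circ\Psi-k\|_{L^1}=2\int(k-k\circ\Psi)_+$, which gives the first inequality. In general, apply this to the positive and negative parts of each component.

For the last inequality, the points within a factor $2$ of either boundary circle of $\mc A$ contribute at most $C$. Elsewhere, use $|\mathsf m|\le C|y|^{-2}$ and $|\nabla\mathsf m|\le C|y|^{-3}$.
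\end{proof}

The second is known, see \cite{BK}. We include the short proof.

\begin{lemma}\label{bmo}
Let $\chi:\mt^2\to\mt^2$ preserve the measure and have Lipschitz constant at most $e^b$, with $b\ge1$. Then
\[
\|f\circ\chi\|_{BMO}\le Cb\|f\|_{BMO}.
\]
\end{lemma}

\begin{proof}
Assume $\|f\|_{BMO}=1$. A ball $B$ is mapped into a ball $B'$, possibly the whole torus, with $|B'|\le Ce^{2b}|B|$. Let $f_{B'}$ be the mean of $f$ on $B'$. By the Jensen and John--Nirenberg inequalities,
\[
\exp\Big(\frac c{|B|}\int_B|f\circ\chi-f_{B'}|\Big)\le\frac1{|B|}\int_{B'}e^{c|f-f_{B'}|}\le Ce^{2b}.\qedhere
\]
\end{proof}

\end{document}
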